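\documentclass[reqno,12pt]{amsproc}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\begin{document}

\title[A lower bound for the eighth moment]{Amplified sixth moments and a lower bound for the eighth moment of the zeta function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove unconditionally that the eighth moment of the Riemann zeta function on the critical line exceeds two ninths of the value conjectured by Conrey and Gonek. In the usual normalization the conjectured constant is $24024$. We obtain $5375$, where the best constant previously known was Soundararajan's $410$.

The main ingredient is a lower bound for the sixth moment weighted by the square of a Dirichlet polynomial. This mean value cannot be evaluated at present, but we recover the part of its predicted value that comes from an explicit region of a simplex.
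\end{abstract}

\maketitle

\section{Introduction}
\label{1}

This note concerns the constant in the eighth moment of the Riemann zeta function. Let $d_k$ be the $k$-fold divisor function, and put
$$
M_k(T):=\int_0^T|\zeta(\tfrac12+it)|^{2k}\,dt,\qquad
a_k:=\prod_p\Big(1-\frac1p\Big)^{k^2}\sum_{m\geq0}\frac{d_k(p^m)^2}{p^m}.
$$
For each positive integer $k$ one expects that
\begin{equation}
\label{conj}
M_k(T)\sim g_k\,\frac{a_k}{(k^2)!}\,T(\log T)^{k^2}.
\end{equation}
This is a theorem of Hardy and Littlewood for $k=1$, with $g_1=1$, and of Ingham for $k=2$, with $g_2=2$. Conrey and Ghosh \cite{CoGh3} conjectured that $g_3=42$, and Conrey and Gonek \cite{CoGo} that
$$
g_4=24024.
$$
Both values agree with the random matrix model of Keating and Snaith \cite{KeSn}. Lower bounds of the order predicted by \eqref{conj} are classical \cite{Ra}, and Harper \cite{Ha} has deduced upper bounds of this order from the Riemann Hypothesis.

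We prove the following.

\begin{theorem}
\label{main}
For all sufficiently large $T$,
$$
\int_0^T|\zeta(\tfrac12+it)|^{8}\,dt\geq 5375\,\frac{a_4}{16!}\,T(\log T)^{16}.
$$
\end{theorem}

\textit{Remark:} No hypothesis is assumed. The constant is a little more than $2/9$ of $24024$, so the theorem stops short of the lower bound predicted by Conrey and Gonek.

Explicit constants in bounds of this kind go back to Conrey and Ghosh \cite{CoGh1}. For the eighth moment they reached $205$ in \cite{CoGh2}, and Soundararajan \cite{So} doubled this to $410$, which is about $1.7\%$ of the conjectured value. We know of no larger constant in the literature, conditional or not.

The sixth moment is much better understood. There the Cauchy--Schwarz inequality leads directly to the twisted fourth moment, an approach that goes back to \cite{So}. The twisted fourth moment was evaluated by Hughes and Young \cite{HuYo} and, for longer twists, by Bettin, Bui, Li and Radziwi\l\l\ \cite{BBLR}. Using it, Durkan and Page \cite{DuPa} obtained $34.4$ in place of $42$. They also give bounds for $5\leq k\leq 11$. The recent preprint \cite{Pre} sharpens the sixth moment bound by means of projections and sums of squares formed from shifted values of Hardy's function. Our argument is also a projection with shifts, and these two papers are the closest to it in method.

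\vspace{2mm}

\textit{Motivating remarks:} For any Dirichlet polynomial $A$,
\begin{equation}
\label{CS}
\int|\zeta|^8\geq\Big(\int|\zeta|^6|A|^2\Big)^2\Big/\int|\zeta|^4|A|^4.
\end{equation}
The denominator can be evaluated when $A$ has length $T^\theta$ with $\theta<1/8$; see \cite{BuHaSu,DuPa}. The numerator cannot be evaluated even for $A=1$. It is however the squared norm of $\zeta^3A$, and we need only bound it from below. We do so by projecting $\zeta^3A$ onto a large space of test functions.

To compute the projection we work with a model of the inner products. One has
$$
\frac{24024}{16!}=\frac1{144}\int_{0<y_1<y_2<y_3<y_4<1}\ \prod_{i<j}(y_j-y_i)^2\,dy .
$$
This is a continuous form of the Schur function expansion of Bump and Gamburd \cite{BuGa}, and integrals of the same shape appear in the work of Keating, Rodgers, Roditty-Gershon and Rudnick \cite{KRRR}. We attach a function on this simplex to each product of four zeta functions or partial sums of zeta functions. The mean values that we need then become inner products of these functions, and a projection is obtained simply by restricting to part of the simplex.

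\vspace{2mm}

\textbf{Notation:} Throughout, $s=\frac12+it$, $L=\log T$ and $e(x)=e^{2\pi ix}$. We write $\chi=\chi(s)$ for the factor in the functional equation $\zeta(s)=\chi(s)\zeta(1-s)$, so that $|\chi|=1$. Averages are denoted by
$$
\langle F\rangle:=\frac1T\int_{\mathbb R}F(t)\,\omega(t/T)\,dt,
$$
where $\omega$ is smooth and supported in $[1,2]$. In Theorem \ref{fourth} and Lemma \ref{twisted}, $\omega$ may be complex and may depend on $T$, provided that it and each of its derivatives stay bounded. Elsewhere it is fixed, non-negative and of mass $1$. We put
$$
\Sigma:=\{0<y_1<y_2<y_3<y_4<1\},\qquad [f_1,f_2,f_3,f_4]:=\det\big(f_i(y_j)\big)_{i,j\leq4}.
$$
Inside such a bracket, $y$ stands for the variable of the functions $f_i$. The letter $\epsilon$ denotes a small positive number, not always the same.

\section{Main tools}
\label{2}

Given shifts $\gamma_1,\dots,\gamma_f$ and a set $I\subset\{1,\dots,f\}$, let $\gamma_I=\sum_{i\in I}\gamma_i$, and let $\sigma_I^{\pm}(n)$ be the Dirichlet coefficients of $\prod_{i\in I}\zeta(z\pm\gamma_i)$. For positive integers $a,b$ put
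$$
Z_I(a,b):=\sum_{am=bn}\frac{\sigma^+_{I^c}(m)\,\sigma^-_I(n)}{am}.
$$
The sum converges absolutely if $\Re(\gamma_i-\gamma_j)>0$ for all $i\notin I$ and $j\in I$. It equals $\prod_{i\notin I,j\in I}\zeta(1+\gamma_i-\gamma_j)$ times an Euler product that is holomorphic for small shifts, and we continue it in this way.

In this notation, Theorem 1.1 of \cite{BBLR} reads as follows.

\begin{theorem}[Bettin, Bui, Li and Radziwi\l\l]
\label{fourth}
Let $\gamma_1,\dots,\gamma_4\ll1/L$, and let
\begin{equation}
\label{AB}
A(z)=\sum_{a\leq T^\vartheta}\frac{\alpha_a}{a^z},\qquad B(z)=\sum_{b\leq T^\vartheta}\frac{\beta_b}{b^z},\qquad \alpha_n,\beta_n\ll n^\epsilon.
\end{equation}
Then
\begin{multline*}
\big\langle\zeta(s+\gamma_1)\zeta(s+\gamma_2)\zeta(1-s-\gamma_3)\zeta(1-s-\gamma_4)A(s)B(1-s)\big\rangle\\
=\sum_{a,b}\alpha_a\beta_b\sum_{|I|=2}\big\langle(t/2\pi)^{\gamma_3+\gamma_4-\gamma_I}\big\rangle Z_I(a,b)
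+O\big(T^{-1/2+2\vartheta+\epsilon}+T^{-1/4+\vartheta+\epsilon}\big).
\end{multline*}
\end{theorem}

We also use the eighth moment of Dirichlet $L$-functions, in a weak form.

\begin{theorem}[Huxley]
\label{huxley}
There is a constant $C$ such that for $K\geq1$ and $\frac12\leq\Re z\leq\frac34$,
$$
\sum_{b\leq K}\ \sum_{\psi\bmod b}|L(z,\psi)|^8\ll K^{2+\epsilon}|z|^C.
$$
\end{theorem}

For primitive characters this follows from the approximate functional equation for $L(z,\psi)^4$ and the large sieve; see \cite{Hu}. A character of conductor $q$ induces at most $K/q$ of the characters in the sum, and the missing Euler factors are $O(K^\epsilon)$, so the version above follows.

Integrals over $\Sigma$ will be evaluated by Andr\'eief's identity,
\begin{equation}
\label{andreief}
\int_\Sigma[f_1,f_2,f_3,f_4]\,[h_1,h_2,h_3,h_4]\,dy=\det\Big(\int_0^1f_ih_j\Big)_{i,j\leq4},
\end{equation}
which holds equally for other intervals and other numbers of functions.

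From these tools we deduce a lower bound for the numerator in \eqref{CS}.

\begin{prop}
\label{amplified}
Fix $0<\theta<1/4$ and a real function $g\in C_c^\infty(\mathbb R)$ that vanishes on $[\theta,\infty)$. Put
$$
A_g:=\sum_n g'''\Big(\frac{\log n}{L}\Big)n^{-s}.
$$
Let $R$ be the union of the following subsets of $\Sigma$:
\begin{align*}
R_0&:=\{y_1+y_2+y_3<\tfrac12\},\\
R_1&:=\{y_1+y_2<\tfrac14,\ \ y_4>\tfrac34+\theta\},\\
R_2&:=\{y_1<\theta,\ \ y_3+y_4>\tfrac32+\theta\}.
\end{align*}
Then
$$
\liminf_{T\to\infty}\frac{\langle|\zeta(s)|^6|A_g|^2\rangle}{a_4L^{16}}\geq\int_R\,[1,y,\tfrac12y^2,g]^2\,dy.
$$
\end{prop}

\textit{Remark:} The recipe of \cite{CFKRS} predicts that the limit exists and equals the same integral taken over all of $\Sigma$. For the amplifier that we use, $R$ carries more than $71\%$ of that integral.

\section{An outline of the proof}
\label{3}

We build test functions out of \emph{factors} of three kinds. Each factor is a function of $t$, and has a \emph{profile} $w:\mathbb R\to\mathbb C$ that does not depend on $T$.

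\begin{enumerate}[(i)]
\item A \emph{free} factor is $C\,m(t)\zeta(s+c/L)$, with $C,c\in\mathbb C$. Here $m$ is smooth and satisfies $(t\frac{d}{dt})^j(m-1)\ll_j1/L$ on $[T,2T]$ for all $j\geq0$. The profile is $w(z)=Ce^{-cz}$.
\item A \emph{low} factor of length $\ell\geq0$ is $\sum_nw(\log n/L)n^{-s}$, where $w\in C_c^\infty(\mathbb R)$ is supported in $(-\infty,\ell]$.
\item A \emph{high} factor of length $\ell\geq0$ is $\chi\sum_nw(1-\log n/L)n^{s-1}$, where $w\in C_c^\infty(\mathbb R)$ is supported in $[1-\ell,\infty)$.
\end{enumerate}

For a factor $X$ put $X^*:=\chi\overline X$. By Stirling's formula, for $\gamma\ll1/L$,
\begin{equation}
\label{stirling}
\chi^{-1}\zeta(s+\gamma)=(t/2\pi)^{-\gamma}\big(1+O(1/t)\big)\zeta(1-s-\gamma),
\end{equation}
where the $j$th derivative of the error term is $O_j(t^{-j-1})$. Hence $X^*$ is again a factor, with profile $\overline{w(1-z)}$. The operation preserves free factors, and it exchanges low and high factors without changing their lengths.

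Every profile can be written as $w(z)=\int e^{-cz}\,d\mu(c)$. For a free factor $\mu$ is a point mass. For the others,
$$
d\mu(c)=\hat w(c)\frac{dc}{2\pi i},\qquad\hat w(c):=\int_{\mathbb R}w(z)e^{cz}\,dz,
$$
on any vertical line. For $c\in\mathbb C^4$ let
$$
D(c;y):=\frac{[e^{-c_1y},e^{-c_2y},e^{-c_3y},e^{-c_4y}]}{\prod_{i<j}(c_i-c_j)}.
$$
This is a determinant of divided differences. It is therefore entire and symmetric in $c$, and bounded when the $\Re c_i$ are bounded. We define the \emph{symbol} of a product $X=X_1X_2X_3X_4$ of four factors to be the function on $\Sigma$ given by
$$
\widetilde X(y):=\int D(c;y)\,d\mu_1(c_1)\cdots d\mu_4(c_4).
$$
It does not depend on the lines of integration. We extend the definition linearly to formal sums of products.

Let $X$ and $Y$ be two such products. Suppose that among the eight factors $X_1,\dots,X_4$, $Y_1^*,\dots,Y_4^*$ there are $l$ low ones, of total length $\ell_-$, and $h$ high ones, of total length $\ell_+$. We call the pair $X,Y$ \emph{admissible} if $l+h\geq4$ and
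\begin{equation}
\label{admissible}
\max(\ell_-,\ell_+)<
\begin{cases}
1/4&\text{if }\max(l,h)=2,\\
1/2&\text{if }\max(l,h)=3,\\
1&\text{if }\max(l,h)\geq4.
\end{cases}
\end{equation}

\textbf{Step 1:} We show that mean values are inner products of symbols.

\begin{lemma}
\label{Step1}
If the pair $X,Y$ is admissible, then
$$
\lim_{T\to\infty}\frac{\langle X\overline Y\rangle}{a_4L^{16}}=\int_\Sigma\widetilde X\,\overline{\widetilde Y}\,dy.
$$
\end{lemma}

\textbf{Step 2:} We find the symbols of the two products that occur in \eqref{CS}.

\begin{lemma}
\label{Step2}
Let $g$ be as in Proposition \ref{amplified}. The symbols of $\zeta(s)^3A_g$ and of $\zeta(s)^2A_gA_g^*$ are respectively
$$
P_g:=[1,y,\tfrac12y^2,g]\qquad\text{and}\qquad Q_g:=\int_0^\theta[1,y,g'(y+u),g'(1-y+u)]\,du.
$$
\end{lemma}

\textbf{Step 3:} We choose the test functions. For $j=0,1,2$, a product \emph{of class $j$} has one free factor, $3-j$ low factors and $j$ high factors, with lengths restricted as follows.
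$$
\begin{array}{c|c|c}
\text{class}&\text{total length of low factors}&\text{total length of high factors}\\ \hline
0&<1/2&0\\
1&<1/4&<1/4-\theta\\
2&\leq\theta&<1/2-\theta
\end{array}
$$

\begin{lemma}
\label{Step3}
The closed linear span in $L^2(\Sigma)$ of the symbols of products of classes $0$, $1$ and $2$ contains $L^2(R)$.
\end{lemma}

\textbf{Step 4:} We check that all the pairs which arise are admissible, and deduce Proposition \ref{amplified}.

\textbf{Step 5:} We evaluate two integrals. The formulas for $P_g$ and $Q_g$ make sense for piecewise linear $g$, and we take a limiting amplifier of this kind.

\begin{lemma}
\label{Step5}
Let $\theta=1/10$ and $g(y)=\max(\theta-y,0)$. Then
$$
\int_RP_g^2\,dy>0.34489\,\frac{\theta^3}{25920},\qquad\int_\Sigma Q_g^2\,dy<0.49588\,\frac{\theta^4}{72}.
$$
\end{lemma}

\textbf{Step 6:} We insert these bounds in \eqref{CS} and remove the smoothing from $g$ and from the average over $t$.

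\section{Some twisted mean values}
\label{4}

The next lemma contains all the arithmetic that we need. The case $\nu=1$ includes the twisted second moment of \cite{BaCoHe}. It is close to the mean values used in \cite{CoGh2,So}, and our proof by stationary phase and characters is the traditional one.

\begin{lemma}
\label{twisted}
Let $f\leq4$, and let $\gamma_1,\dots,\gamma_f\ll1/L$ satisfy $|\gamma_i-\gamma_j|\gg1/L$ for $i\neq j$. Let $A$ and $B$ be as in \eqref{AB}, and let $\nu$ be a fixed integer. Suppose that one of the following holds:
\begin{enumerate}[(a)]
\item $\nu\leq0$ and $\vartheta<1$;
\item $\nu=1$ and $\vartheta<1/2$;
\item $\nu=2$, $f=4$ and $\vartheta<1/4$.
\end{enumerate}
Then for some $\eta>0$,
\begin{equation}
\label{twistedeq}
\Big\langle\chi^{-\nu}A(s)B(1-s)\prod_{i\leq f}\zeta(s+\gamma_i)\Big\rangle
=\sum_{a,b}\alpha_a\beta_b\sum_{|I|=\nu}\big\langle(t/2\pi)^{-\gamma_I}\big\rangle Z_I(a,b)+O(T^{-\eta}).
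\end{equation}
For $\nu<0$ the sum over $I$ is empty.
\end{lemma}

\begin{proof}
In case (c), apply \eqref{stirling} to $\gamma_3$ and $\gamma_4$, absorb the resulting smooth factors into $\omega$, and use Theorem \ref{fourth}.

In the other cases write $\sigma=\sigma^+_{\{1,\dots,f\}}$. For $t\in[T,2T]$, a contour shift gives
$$
\prod_{i\leq f}\zeta(s+\gamma_i)=\sum_m\frac{\sigma(m)}{m^s}e^{-m/T^{100}}+O(T^{-10}).
$$
Up to a negligible error, the left hand side of \eqref{twistedeq} is therefore
\begin{equation}
\label{expanded}
\sum_{a,b,m}\frac{\alpha_a\beta_b\sigma(m)}{\sqrt{abm}}\,e^{-m/T^{100}}\,\big\langle\chi^{-\nu}(am/b)^{-it}\big\rangle.
\end{equation}
The phase in the last average has derivative $\nu\log(t/2\pi)-\log(am/b)+O(|\nu|/t)$. In case (a) this is $\gg T^{-\vartheta}$ in absolute value, unless $\nu=0$ and $am=b$. Repeated integration by parts then shows that the average is smaller than any power of $T$. The terms with $\nu=0$ and $am=b$ give $\sum\alpha_a\beta_b\langle1\rangle Z_\emptyset(a,b)$, as required.

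In case (b), the average $\langle\chi^{-1}x^{-it}\rangle$ is likewise negligible unless $T/100\leq x\leq T$. In that range, stationary phase at $t=2\pi x$ gives
$$
\langle\chi^{-1}x^{-it}\rangle=\frac{2\pi\sqrt x}{T}\,e(-x)\,\omega\Big(\frac{2\pi x}{T}\Big)+O(T^{-3/2}).
$$
The error term contributes $O(T^{-1+\vartheta+\epsilon})$ to \eqref{expanded}, and the exponential weight may now be dropped. Let $\Omega(z)=\int\omega(u)u^{z-1}\,du$. By Mellin inversion, what remains is
\begin{equation}
\label{mellin}
\frac{2\pi}{T}\sum_b\frac{\beta_b}{b}\cdot\frac1{2\pi i}\int_{(2)}\Omega(z)\Big(\frac{bT}{2\pi}\Big)^zE_b(z)\,dz,
\end{equation}
where
$$
E_b(z):=\sum_a\frac{\alpha_a}{a^z}\sum_{m_1,\dots,m_f}\frac{e(-am_1\cdots m_f/b)}{m_1^{z+\gamma_1}\cdots m_f^{z+\gamma_f}}.
$$
Splitting the $m_i$ into classes modulo $b$ expresses $E_b$ through products of Hurwitz zeta functions. So $E_b$ has at most simple poles, at the points $1-\gamma_j$, and its residues are meromorphic in the shifts.

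Suppose for a moment that $\Re\gamma_i>\Re\gamma_j$ for all $i\neq j$. The sums over these $m_i$ then converge absolutely near $1-\gamma_j$. The sum over $m_j$ has residue $1$ if $b$ divides $a\prod_{i\neq j}m_i$, and has no pole otherwise. Hence
$$
\mathop{\mathrm{Res}}_{z=1-\gamma_j}E_b(z)=b^{\gamma_j}\sum_a\alpha_aZ_{\{j\}}(a,b),
$$
and by continuation this holds in general. We move the line in \eqref{mellin} to $\Re z=\frac12+\epsilon$. Since $(T/2\pi)^{-\gamma_j}\Omega(1-\gamma_j)=\langle(t/2\pi)^{-\gamma_j}\rangle$, the residues give the main term of \eqref{twistedeq}.

It remains to bound $E_b$ on the new line. Let $d_1$ and $d_2$ be the parts of $a$ and of $m_1\cdots m_f$ composed of primes dividing $b$. Expanding in characters modulo $b$, we have
$$
E_b(z)=\frac1{\varphi(b)}\sum_{d_1,d_2\mid b^\infty}\frac{\sigma(d_2)}{(d_1d_2)^z}\sum_{\psi\bmod b}\tau(\overline\psi,-d_1d_2)\Big(\sum_n\frac{\alpha_{d_1n}\psi(n)}{n^z}\Big)\prod_{i\leq f}L(z+\gamma_i,\psi),
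$$
where $\tau(\psi,d)=\sum_{u\bmod b}\psi(u)e(ud/b)$. By \cite[Theorem 9.12]{MoVa},
$$
|\tau(\psi,d)|\leq\sqrt{b\,(b,d)}\leq\sqrt{b|d|}.
$$
Moreover $\sum_{d_1,d_2\mid b^\infty}|\sigma(d_2)|(d_1d_2)^{-\epsilon}\ll b^\epsilon$. By orthogonality, and since $b\leq T^\vartheta$,
$$
\sum_{\psi\bmod b}\Big|\sum_n\frac{\alpha_{d_1n}\psi(n)}{n^z}\Big|^2\ll T^{\vartheta+\epsilon}
$$
uniformly in $d_1$. The Cauchy--Schwarz inequality now gives
$$
E_b(z)\ll b^{-1/2}\,T^{\vartheta/2+\epsilon}\Big(\sum_{\psi\bmod b}\ \prod_{i\leq f}|L(z+\gamma_i,\psi)|^2\Big)^{1/2}.
$$
As $f\leq4$, a second application of it and Theorem \ref{huxley} show that
$$
\sum_{K/2<b\leq K}|E_b(z)|\ll K\,T^{\vartheta/2+\epsilon}|z|^C\qquad(1\leq K\leq T^\vartheta).
$$
Since $\Omega$ decays rapidly, these $b$ contribute $O(K^{1/2}T^{-1/2+\vartheta/2+\epsilon})$ to the shifted integral. The total is $O(T^{-1/2+\vartheta+\epsilon})$, which proves case (b).
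\end{proof}

\section{Some computations with determinants}
\label{5}

For $c\in\mathbb C^8$ and a subset $J\subset\{1,\dots,8\}$ with four elements, put
$$
K_J(c):=\frac{\exp(-\sum_{j\in J}c_j)}{\prod_{i\notin J,\,j\in J}(c_i-c_j)},\qquad K(c):=\sum_{|J|=4}K_J(c).
$$
This sum of seventy terms is the leading part of the conjecture of \cite{CFKRS} for the shifted eighth moment. The following identity is a limiting form of one in \cite{BuGa}. We give a direct proof.

\begin{lemma}
\label{identity}
For $c,b\in\mathbb C^4$,
$$
K(c,-b)=e^{b_1+\dots+b_4}\int_\Sigma D(c;y)D(b;y)\,dy.
$$
In particular $K$ is entire, and it is bounded when the real parts of its arguments are bounded.
\end{lemma}

\begin{proof}
By \eqref{andreief}, the right hand side is
$$
\det\Big(\frac{e^{b_j}-e^{-c_i}}{c_i+b_j}\Big)\Big/\prod_{i<j}(c_i-c_j)(b_i-b_j).
$$
Expand the determinant as that of a sum of two matrices. There is one term for each set $U$ of rows and each set $V$ of columns with $|U|=|V|$, and it contains the exponential $\prod_{i\in U}e^{-c_i}\prod_{j\notin V}e^{b_j}$. We claim that this term is $K_J(c,-b)$, where $J=U\cup\{4+j:j\notin V\}$.

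Both sides are symmetric in $c$ and in $b$, so we may take $U=V=\{1,\dots,r\}$. We evaluate the two minors by Cauchy's formula,
$$
\det\Big(\frac1{c_i+b_j}\Big)=\frac{\prod_{i<j}(c_i-c_j)(b_i-b_j)}{\prod_{i,j}(c_i+b_j)}.
$$
The coefficient of the exponential is then the reciprocal of
$$
(-1)^r\prod_{i,j\leq r}(c_i+b_j)\prod_{i,j>r}(c_i+b_j)\prod_{i\leq r<j}(c_i-c_j)(b_i-b_j).
$$
As $(-1)^r=(-1)^{r^2}$, this product is the denominator of $K_J(c,-b)$.
\end{proof}

We also need an integral in three variables. For $0\leq v\leq\ell$ put
$$
V(v,\ell):=2160\int_{\substack{0<x_1<x_2<x_3<\ell\\ x_1+x_2<v}}\ \prod_{i<j}(x_j-x_i)^2\,dx.
$$
Without the condition $x_1+x_2<v$ this would equal $\ell^9$, by \eqref{andreief}.

\begin{lemma}
\label{three}
We have $V(v,\ell)=\ell^9G(v/\ell)$, where
$$
G(r):=18r^4-36r^5+24r^6-\tfrac{36}7r^7+\tfrac9{14}r^8-\tfrac{15}{28}r^9.
$$
The function $V$ is convex in $\ell$ for $\ell\geq v$, and convex in $v$ for $v\leq\ell/2$.
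\end{lemma}

\begin{proof}
By scaling we may take $\ell=1$. Put $p=x_1+x_2$, $d=x_2-x_1$, $u=x_3-p/2$ and $q=1-p/2$. Then
\begin{align*}
V(v,1)&=1080\int_0^v\int_0^pd^2\int_{d/2}^q\Big(u^2-\frac{d^2}4\Big)^2\,du\,\mathrm dd\,dp\\
&=\int_0^v\big(72q^5p^3-36q^3p^5+\tfrac{135}{14}qp^7-\tfrac94p^8\big)\,dp=G(v).
\end{align*}
The derivative $\partial V/\partial\ell$ is a positive multiple of the integral of $(x_2-x_1)^2(\ell-x_1)^2(\ell-x_2)^2$ over a fixed subset of $[0,v]^2$, so it increases with $\ell$. Finally,
$$
G''(r)=72r^2(1-r)(3-7r+3r^2)+r^6\big(36-\tfrac{270}7r\big),
$$
which is non-negative on $[0,\frac12]$.
\end{proof}

\section{A proof of the main result}
\label{6}

We now carry out the six steps of section \ref{3}.

\vspace{2mm}

\textbf{Step 1.}
\begin{proof}[Proof of Lemma \ref{Step1}]
Exchanging $X$ and $Y$ conjugates both sides and exchanges $l$ with $h$, so we may suppose that $h\geq l$. Put $X_{4+j}=Y_j^*$, so that $X\overline Y=\chi^{-4}X_1\cdots X_8$. If $Y_j$ has measure $\mu$, then the measure of $Y_j^*$ is the image of $e^{-\bar c}\,\overline{d\mu(c)}$ under $c\mapsto-\bar c$. By Lemma \ref{identity}, it is therefore enough to prove that
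\begin{equation}
\label{eight}
\frac{\langle\chi^{-4}X_1\cdots X_8\rangle}{a_4L^{16}}\longrightarrow\int K(c)\,d\mu_1(c_1)\cdots d\mu_8(c_8).
\end{equation}

We may take $C=1$ in each free factor. With the multipliers $m(t)$ held fixed, both sides of \eqref{eight} are entire in the parameters $c_i$ of the free factors. By the maximum modulus principle, it suffices to prove uniform convergence on the circles $|c_i|=\rho+i$, for each fixed $\rho\geq10$. We place $\mu_i$ on the line $\Re c_i=2\rho+i$ if $X_i$ is low, and on the line $\Re c_i=-2\rho-i$ if $X_i$ is high. Then $|c_i-c_j|\geq1$ for all $i\neq j$.

Let $A(s)$ be the product of the low factors, and let $\chi^hB(1-s)$ be the product of the high factors. By \eqref{admissible}, Lemma \ref{twisted} applies with $\nu=4-h$ and $\gamma_i=c_i/L$, once the multipliers are absorbed into $\omega$. Its main term is a sum over sets $I$ of $4-h$ free indices. The average over $t$ in the term $I$ tends to $\exp(-\sum_{i\in I}c_i)$.

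Let $J$ be the union of $I$ and the high indices. Inserting $w_i(z)=\int e^{-c_iz}\,d\mu_i(c_i)$ in the coefficients of $A$ and $B$, we get
\begin{equation}
\label{diagonal}
\sum_{a,b}\alpha_a\beta_bZ_I(a,b)=\int\exp\Big(-\sum_{j\text{ high}}c_j\Big)\,\mathcal Z_J(c/L)\prod_{i\text{ not free}}d\mu_i(c_i),
\end{equation}
where, for eight shifts $\gamma$,
$$
\mathcal Z_J(\gamma):=\sum_n\frac{\sigma^+_{J^c}(n)\sigma^-_J(n)}{n}=\mathcal A_J(\gamma)\prod_{i\notin J,\,j\in J}\zeta(1+\gamma_i-\gamma_j).
$$
Here $\mathcal A_J$ is an Euler product, holomorphic and bounded for $|\Re\gamma_i|<1/10$, with $\mathcal A_J(0)=a_4$. The identity \eqref{diagonal} holds by absolute convergence when $\Re(c_i-c_j)>0$ for all free $i\notin I$ and all $j\in I$. It extends to the polydisc $|c_i|<\rho+9$ of free parameters by meromorphic continuation.

On our contours $L^{-16}\mathcal Z_J(c/L)$ is bounded by a fixed polynomial in $|c|$, and it tends locally uniformly to $a_4\prod_{i\notin J,j\in J}(c_i-c_j)^{-1}$. The $\hat w_i$ decay rapidly. So the left hand side of \eqref{eight} tends uniformly to
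$$
\sum_J\int K_J(c)\,d\mu_1\cdots d\mu_8,
$$
where $J$ runs over the four-element sets that contain every high index and no low index.

We finish by showing that the integral vanishes for every other $J$. Suppose that $J$ contains a low index. Translate all the low variables simultaneously by $x>0$. Their mutual differences are unchanged and they move away from the other variables, so no pole is crossed. For a low factor of length $\ell$, two integrations by parts give
$$
\hat w(c)\ll|c|^{-2}e^{\ell\,\Re c}\qquad(\Re c\geq1).
$$
The integral is thus $O(e^{(\ell_--1)x})$. Since $\ell_-<1$, letting $x\to\infty$ shows that it is zero.

Suppose instead that $J$ omits a high index, and translate all the high variables by $-x$. For a high factor of length $\ell$ we have $\hat w(c)\ll|c|^{-2}e^{(1-\ell)\Re c}$ when $\Re c\leq-1$. The numerator of $K_J$ grows by at most $e^{(h-1)x}$. The integral is thus $O(e^{(\ell_+-1)x})$, and again it is zero. This proves \eqref{eight}.
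\end{proof}

\vspace{2mm}

\textbf{Step 2.}
\begin{proof}[Proof of Lemma \ref{Step2}]
Letting parameters coalesce, we have
$$
D(0,0,0,c;y)=\frac{[1,y,\frac12y^2,e^{-cy}]}{(-c)^3},\qquad
D(0,0,c,-b;y)=\frac{[1,y,e^{-cy},e^{by}]}{c^2b^2(c+b)}.
$$
Write $g(z)=\int e^{-cz}\,d\mu(c)$ on the line $\Re c=1$. The measure of $A_g$ is $(-c)^3d\mu(c)$, and this gives the first formula.

The profile of $A_g^*$ is $g'''(1-z)=\int(-b)^3e^{-b}e^{bz}\,d\mu(b)$. The second symbol is therefore
$$
\iint\frac{cb}{c+b}\,[1,y,e^{-cy},e^{-b(1-y)}]\,d\mu(c)\,d\mu(b).
$$
Now write $(c+b)^{-1}=\int_0^\infty e^{-(c+b)u}\,du$, and use $g'(z)=-\int ce^{-cz}\,d\mu(c)$. This gives $Q_g$, because $g'(y+u)=0$ for $y\geq0$ and $u\geq\theta$.
\end{proof}

\vspace{2mm}

\textbf{Step 3.}
\begin{proof}[Proof of Lemma \ref{Step3}]
Let $\mathcal V$ be the closed span, and let $w_1,\dots,w_4$ be the profiles of a product of class $j$. Then
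$$
[w_1,w_2,w_3,w_4]=\int D(c;y)\prod_{i<k}(c_i-c_k)\,d\mu_1\cdots d\mu_4.
$$
Multiplying $\mu_i$ by $c_i$ replaces $w_i$ by $-w_i'$, which changes neither the kind of the factor nor its length. On expanding the polynomial, we see that $[w_1,w_2,w_3,w_4]\in\mathcal V$. Exponentials span a dense subspace of $L^2[0,1]$. So this remains true if the profile of the free factor is replaced by any element of $L^2[0,1]$.

Let $y^0\in R_j$, and choose disjoint open intervals $U_i\subset(0,1)$ around its coordinates. Let $w_i\in C_c^\infty(U_i)$. We regard the first $3-j$ of these functions as low profiles and the last $j$ as high profiles. If the $U_i$ are short enough, then the inequalities defining $R_j$ imply the length conditions of class $j$. Hence $\mathcal V$ contains $[w_1,w_2,w_3,w_4]$, which on $\Sigma$ is equal to $\prod w_i(y_i)$.

It follows that $\mathcal V\supset L^2(U_1\times\dots\times U_4)$. Countably many such boxes cover $R$, and the lemma follows.
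\end{proof}

\vspace{2mm}

\textbf{Step 4.}
\begin{proof}[Proof of Proposition \ref{amplified}]
Let $X=\zeta(s)^3A_g$, and note that $A_g$ is a low factor of length $\theta$. If $Y$ has class $j$, then the pair $X,Y$ has $l=1+j$ and $h=3-j$.
\begin{itemize}
\item For $j=0$ we have $h=3$, $\ell_-=\theta$ and $\ell_+<1/2$.
\item For $j=1$ we have $l=h=2$, and both lengths are less than $1/4$.
\item For $j=2$ we have $l=3$, $\ell_-<1/2$ and $\ell_+\leq\theta$.
\end{itemize}
In each case the pair is admissible.

Next let $Y$ and $Y'$ have classes $i$ and $j$. Then $l=3-i+j$ and $h=3+i-j$. If $i=j$, both lengths are less than $1/2$. If $i\neq j$, then $\max(l,h)\geq4$ and both lengths are less than $1$. So these pairs are also admissible.

Now let $Y$ be any fixed finite linear combination of products of the three classes. We have $|X|^2\geq2\Re X\overline Y-|Y|^2$. By Lemmas \ref{Step1} and \ref{Step2},
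$$
\liminf_{T\to\infty}\frac{\langle|X|^2\rangle}{a_4L^{16}}\geq2\Re\int_\Sigma P_g\,\overline{\widetilde Y}\,dy-\int_\Sigma|\widetilde Y|^2\,dy.
$$
By Lemma \ref{Step3} we may let $\widetilde Y$ tend to $P_g\mathbf 1_R$ in $L^2(\Sigma)$. The right hand side then tends to $\int_RP_g^2\,dy$.
\end{proof}

\vspace{2mm}

\textbf{Step 5.}
\begin{proof}[Proof of Lemma \ref{Step5}]
We begin with $Q_g$, which for this $g$ is
$$
Q_g=\int_0^\theta[1,y,\mathbf 1_{[0,u]},\mathbf 1_{[1-u,1]}]\,du.
$$
The Gram determinant of $1$ and $y$ is $1/12$, and an orthonormal basis of their span is $1$, $\sqrt3(1-2y)$. Project onto the orthogonal complement of this span. The inner products of $\mathbf 1_{[0,u]}$ with $\mathbf 1_{[0,v]}$ and with $\mathbf 1_{[1-v,1]}$ become respectively
$$
p=\min(u,v)-uv-3uv(1-u)(1-v),\qquad q=-uv+3uv(1-u)(1-v).
$$
By \eqref{andreief} and the symmetry $y\mapsto1-y$,
\begin{align*}
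\int_\Sigma Q_g^2\,dy&=\frac1{12}\int_0^\theta\!\!\int_0^\theta(p+q)(p-q)\,du\,dv\\
&=\frac1{6}\int_0^\theta\!\!\int_0^vu^2(1-2v)\big(1-6v(1-u)(1-v)\big)\,du\,dv\\
&=\frac{\theta^4}{72}\Big(1-\frac{32}5\theta+15\theta^2-\frac{102}7\theta^3+\frac92\theta^4\Big).
\end{align*}
At $\theta=1/10$ the last bracket is $0.495878\ldots$, as required.

We turn to $P_g$. For $E\subset\Sigma$ put
$$
\lambda(E):=\frac{25920}{\theta^3}\int_EP_g^2\,dy.
$$
On an interval of length $\ell$, the Gram determinant of $1,y,\frac12y^2$ is $\ell^9/8640$. Let $\theta\leq\ell\leq1$ and $r=\theta/\ell$. Using the first three Legendre polynomials, we find that the squared distance in $L^2[0,\ell]$ from $g$ to the quadratic polynomials is
$$
\frac{\theta^3}3-\frac{\theta^4}{4\ell}\Big(1+3\big(1-\tfrac23r\big)^2+5(1-r)^4\Big)=\frac{\theta^3}3\,\delta(r),
$$
where
$$
\delta(r):=1-\tfrac{27}4r+18r^2-\tfrac{47}2r^3+15r^4-\tfrac{15}4r^5.
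$$
Hence, by \eqref{andreief},
\begin{equation}
\label{top}
\lambda\{y_4<\ell\}=\ell^9\,\delta(\theta/\ell).
\end{equation}

The function $P_g$ vanishes when $y_1>\theta$. When $y_1<\theta<y_2$, we have
\begin{equation}
\label{product}
\frac{25920}{\theta^3}P_g^2=\frac{3(\theta-y_1)^2}{\theta^3}\cdot2160\prod_{2\leq i<j\leq4}(y_j-y_i)^2.
\end{equation}
Let $x$ be a random variable on $[0,\theta]$ with density $3(\theta-x)^2/\theta^3$. Then $\mathbb Ex=\theta/4=1/40$, and
$$
F(b):=\mathbb E(b+x)^9=\frac{(b+\theta)^{12}-b^{12}-12b^{11}\theta-66b^{10}\theta^2}{220\,\theta^3}.
$$
If $y_1<\theta$ and $y_1+y_2>1/4$, then $y_2>\theta$. So \eqref{product} gives, for $1/4\leq\ell\leq1$,
\begin{equation}
\label{bottom}
\lambda\{y_1+y_2>\tfrac14,\ y_4<\ell\}=F(\ell-\tfrac14).
\end{equation}

We use three disjoint subsets of $R$. The first is $R_1$. By \eqref{top} and \eqref{bottom}, with $\ell=1$ and $\ell=17/20$,
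\begin{align*}
\lambda(R_1)&=\delta(\tfrac1{10})-(\tfrac{17}{20})^9\delta(\tfrac2{17})-F(\tfrac34)+F(\tfrac35)\\
&>0.48296-0.09718-0.10326+0.01509=0.29761.
\end{align*}

The second is $R_2'=R_2\cap\{y_1+y_2>\frac14\}$. Here $y_2,y_3,y_4$ lie in $(\frac14-y_1,1)$, and $(1-y_4)+(1-y_3)<\frac25$. By \eqref{product}, Lemma \ref{three} and Jensen's inequality,
$$
\lambda(R_2')=\mathbb E\,V(\tfrac25,\tfrac34+x)\geq V(\tfrac25,\tfrac{31}{40})>0.03672.
$$

The third is $R_0'=R_0\cap\{y_2>\theta,\ y_4<\frac{17}{20}\}$. It does not meet $R_2$, since $y_3<\frac12$ on $R_0$. Here $y_2,y_3,y_4$ lie in $(\theta,\frac{17}{20})$, and $(y_2-\theta)+(y_3-\theta)<\frac3{10}-y_1$. In the same way,
$$
\lambda(R_0')=\mathbb E\,V(\tfrac3{10}-x,\tfrac34)\geq V(\tfrac{11}{40},\tfrac34)>0.01056.
$$
Adding the three bounds gives $\lambda(R)>0.34489$.
\end{proof}

\vspace{2mm}

\textbf{Step 6.}
\begin{proof}[Proof of Theorem \ref{main}]
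Let $\theta=1/10$, and let $g$ be as in Proposition \ref{amplified}. The product $X=\zeta(s)^2A_gA_g^*$ satisfies $|X|^2=|\zeta(s)A_g|^4$. The pair $X,X$ has $l=h=2$ and both lengths equal to $2\theta<1/4$, so it is admissible. By Lemmas \ref{Step1} and \ref{Step2},
$$
\frac{\langle|\zeta(s)A_g|^4\rangle}{a_4L^{16}}\longrightarrow\int_\Sigma Q_g^2\,dy.
$$
The inequality \eqref{CS} and Proposition \ref{amplified} now give
$$
\liminf_{T\to\infty}\frac{\langle|\zeta(s)|^8\rangle}{a_4L^{16}}\geq\Big(\int_RP_g^2\,dy\Big)^2\Big/\int_\Sigma Q_g^2\,dy,
$$
whenever the denominator is not zero.

The left hand side does not depend on $g$. Let $g$ tend to $\max(\theta-y,0)$ uniformly on $[0,\infty)$, in such a way that $g'$ converges boundedly almost everywhere there. Both integrals converge to those of Lemma \ref{Step5}. Since
$$
16!\cdot\frac{72\,\theta^2}{25920^2}=24024\cdot\frac{14}{15},
$$
we conclude that
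$$
\liminf_{T\to\infty}\frac{16!\,\langle|\zeta(s)|^8\rangle}{a_4L^{16}}\geq24024\cdot\frac{14}{15}\cdot\frac{0.34489^2}{0.49588}>5378.
$$

Finally, choose $\omega$ of mass $1$ with $0\leq\omega\leq5378/5377$. For all large $T$,
$$
\int_T^{2T}|\zeta(\tfrac12+it)|^8\,dt\geq5377\,\frac{a_4}{16!}\,T(\log T)^{16}.
$$
Applying this with $T/2,T/4,\dots,T/2^{20}$ in place of $T$ and adding, we obtain Theorem \ref{main}.
\end{proof}

\end{document}
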